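\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[teo]{Example}
\numberwithin{equation}{section}

\title[Stable naked singularities of self-interacting scalar fields]{Stable naked singularities in the collapse of a self-interacting scalar field with non-negative potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The spherical collapse of a real scalar field with a smooth potential $V\ge0$ is studied. We exhibit a class of potentials for which an open set of regular, asymptotically flat data, including smooth compactly supported ones, evolves to a globally naked singularity. Thus weak cosmic censorship fails in spherical symmetry for smooth data, although the dominant energy condition holds. The class contains entire functions, and it imposes no further restriction on $V$ in any given bounded interval.
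\end{abstract}

\maketitle

\section{Introduction}

Much of what is rigorously known about cosmic censorship comes from spherically symmetric scalar fields. The state of the problem is quite different according to whether or not the field has a potential.

For the free massless field, Christodoulou constructed naked singularities \cite{c94} and proved that every naked singularity is unstable under rough perturbations \cite{c99} (see also \cite{ll}). An and Tan \cite{at} treated the charged field, and Cicortas \cite{cic} proved censorship for $C^k$ data in $2+1$ dimensions with negative cosmological constant. In the opposite direction, Zheng \cite{z}, using \cite{sz}, showed that the examples of \cite{c94} with small self-similarity parameter are stable in a localized H\"older topology. The data in that theorem are not smooth: they are only $C^{1,\alpha}$ on the past cone of the singularity.

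Less is known for self-interacting fields. Hertog, Horowitz and Maeda \cite{hhm} argued that potentials taking negative values may violate censorship generically, but Dafermos \cite{daf} excluded their original scenario. Homogeneous naked singularities were found in \cite{hsf,gj}. Giamb\`o, Giannoni and Magli \cite{ggm} then proved that they are exceptional among homogeneous solutions, for a wide class of potentials, and asked whether non-genericity persists for fields which are both inhomogeneous and self-interacting. A numerical study of self-similar solutions with positive exponential potentials \cite{za} found black holes and no naked singularities.

We show here that, for general non-negative potentials and regular data, the answer is negative. There are smooth potentials $V\ge0$ for which \emph{every} datum in a non-empty open set forms a singularity in finite time, with no trapped surfaces and with an incomplete future null infinity (Theorem \ref{thm:main}). The open set contains smooth compactly supported data. One may take for $V$ an exponential times a trigonometric polynomial. One may also let $V$ coincide with any preferred non-negative potential vanishing at the origin, on as large a bounded interval as desired. To our knowledge this is the first open set of smooth data forming naked singularities for a single real scalar field.

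The potential is a sequence of thin barriers of geometrically increasing height. An imploding wave is reflected by a barrier until, at some distance from the centre, it has enough energy to pass over the top. The region in which it has passed then expands almost at the speed of light and emits a new, much sharper, imploding wave. This wave reaches the next barrier, and the process repeats. We shape the barrier so that the new wave belongs, up to a small error, to the same two-parameter family as the old one, and so that the induced map on the parameters is a contraction. This is the source of stability. The mass ratio stays small at all scales, so no horizon forms.

\section{Inhomogeneous models}\label{sec:models}

With the normalization of \cite{ggm}, the field equations are
\[
G_{\mu\nu}=2\phi_\mu\phi_\nu-\big(\phi^\alpha\phi_\alpha+2V(\phi)\big)g_{\mu\nu},\qquad \Box\phi=V'(\phi).
\]
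We consider potentials in the set
\[
\mathfrak P=\{V\in C^\infty(\R):\ V\ge0,\ V(0)=0\},
\]
so that the dominant energy condition holds. Following \cite{c86}, we write the metric as
\[
-4g\bar g\,du^2-4g\,du\,dr+r^2d\Omega^2,\qquad g=\bar g=1\ \text{ at } r=0 .
\]
Set $h=\partial_r(r\phi)$, and let $\D=\partial_u-\bar g\,\partial_r$ be the derivative along ingoing light rays. The equations become
\begin{equation}\label{eq:efe}
(\log g)_r=r\phi_r^2,\qquad (r\bar g)_r=g(1-2r^2V),\qquad \D h=\bar g_r(h-\phi)-grV'(\phi).
\end{equation}
The mass $m=\frac r2(1-\bar g/g)$ satisfies
\begin{equation}\label{eq:mass}
m_r=\frac{r^2}2\Big(1-\frac{2m}r\Big)\phi_r^2+r^2V,\qquad \D m=-\frac{r^2}{2g}(\D\phi)^2-r^2\bar gV .
\end{equation}

As in \cite{c86,c99}, data $\phi_0$ are given on the cone $u=0$. We take them in the Banach space $\mathcal X$ of functions with $\phi_0\in C^1[0,\infty)$, $r\phi_0\in C^2[0,\infty)$ and finite norm
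\[
\sup_r\,(1+r)^2\big(|\phi_0|+|\phi_0'|\big)+\sup_r|(r\phi_0)''| .
\]
We use the standard local theory. Inside any ingoing ray, data with $2m/r<1$ determine a unique solution with $h\in C^1$, which continues as long as $\|h\|_{C^1}$ and $(1-2m/r)^{-1}$ remain bounded. This follows by iteration along characteristics as in \cite{c86}, since the potential only adds locally Lipschitz terms of lower order.

We say that a datum \emph{forms a naked singularity} if, for some $u_\infty<\infty$:
\begin{enumerate}
\item the solution exists, with $2m/r<1$, for all $0\le u<u_\infty$ and $0\le r<\infty$;
\item the scalar curvature is unbounded on the axis as $u\to u_\infty$;
\item the ingoing radial null geodesics issuing from $u=0$ with $dr/ds=-1$ have uniformly bounded affine length.
\end{enumerate}
By (1) and (2), this strip is the maximal development. Condition (3) is the incompleteness of future null infinity in the sense of \cite{c99b}. (Our normalization is equivalent to the one used there, because $g$ and $\bar g$ are bounded above and below on the initial cone.)

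Writing $\phi=\varepsilon\psi+\mathrm{const}$, $V=\varepsilon^2U(\psi)$ and $H=\partial_r(r\psi)$, we obtain
\begin{equation}\label{eq:resc}
(\log g)_r=\varepsilon^2r\psi_r^2,\quad (r\bar g)_r=g(1-2\varepsilon^2r^2U),\quad \D H=\bar g_r(H-\psi)-grU'(\psi).
\end{equation}
The next two sections concern the case $\varepsilon=0$. There we use the coordinates $u$ and $v=u+r$, in which
\begin{equation}\label{eq:flat}
(r\psi)_{uv}=-rU'(\psi),\qquad H=(r\psi)_v .
\end{equation}

\section{Qualitative analysis of the free waves}\label{sec:free}

If $U=0$, then $H=f(v)$ and $\psi(u,v)$ is the average of $f$ over $[u,v]$. In particular
\begin{equation}\label{eq:grad}
\psi_u=\int_0^1(1-s)f'(u+sr)\,ds,\qquad \psi_v=\int_0^1sf'(u+sr)\,ds .
\end{equation}
We put $p=r\psi_v=f(v)-\psi$, $q=r\psi_u=\psi-f(u)$ and $E=\psi_u\psi_v$. The level set $\psi=0$ is called the \emph{contact curve}. A point of it where $E=1$ is called a \emph{threshold point}, and values at such a point carry a lower star.

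Our model waves $\psi_\omega$ have the profiles
\[
f_\omega(v)=-D+K\max(v,0)^{1/3},\qquad \omega=(D,K),\quad D,K>0 .
\]
In $u>0$, parametrize the contact curve by $\lambda=(u/v)^{1/3}\in(0,1]$, so that $\lambda=1$ on the axis. Set $\lambda_2=1+\lambda+\lambda^2$ and $\lambda_3=\lambda_2+\lambda^3$. The equation $\psi_\omega=0$ reads $Kv^{1/3}=4D\lambda_2/(3\lambda_3)$. It gives $p=D\hat p$, $q=D\hat q$, $r=(D/K)^3\hat r$ and $E=K^6D^{-4}G$, where
\begin{gather*}
\hat p=\frac{(1-\lambda)(1+2\lambda+3\lambda^2)}{3\lambda_3},\quad
\hat q=\frac{(1-\lambda)(3+2\lambda+\lambda^2)}{3\lambda_3},\quad
\hat r=\frac{64(1-\lambda)\lambda_2^4}{27\lambda_3^3},\\
G=\frac{\hat p\hat q}{\hat r^2}=\frac{81}{4096}(3+2\xi+3\xi^2)(1+\xi)^2(1-\xi)^4,\qquad \xi=\frac{\lambda}{\lambda_2}\le\frac13 .
\end{gather*}
Since $d\log G/d\xi\le1+2-4<0$, the quantity $E$ increases outwards along the contact curve, with non-zero derivative off the axis.

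Fix $\omega_0=(85,K_0)$ with $K_0^6\,G(1/4)=85^4$. Its threshold point is $\lambda=1/4$, where $p_*=27$ and $q_*=57$. We call $r_0$ the radius of this point. On the axis $E=G(1)/G(1/4)=0.661\ldots$ For $\omega$ near $\omega_0$ define
\begin{equation}\label{eq:Pi}
\Pi(\omega)=\Big(58+p_*,\ K_0\,(p_*/27)^{4/3}(r_0/r_*)^{1/3}\Big).
\end{equation}
This will turn out to be the parameter of the wave emitted by the barrier.

\begin{lem}\label{lem:contr}
The point $\omega_0$ is a fixed point of $\Pi$, and the eigenvalues of $d\Pi(\omega_0)$ have modulus less than $1$.
\end{lem}

\begin{proof}
The first claim is clear. Use the coordinates $z_1=\log(D^2/K^3)$ and $z_2=\log D$, in which the threshold condition is $\log G(\lambda)=2z_1$. At $\lambda=1/4$ the logarithmic derivatives of $\hat p$, $\hat r$ and $G$ are $-1216/2295$, $-1024/1785$ and $-1.2846\ldots$ Hence
\[
d\log p_*=j_1dz_1+dz_2,\qquad d\log r_*=(1+j_2)dz_1+dz_2,
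\]
with $j_1=5054/6127$ and $j_2=5472/6127$. The coordinates $\tilde z_i$ of $\Pi(\omega)$ satisfy
\[
d\tilde z_2=\alpha\,d\log p_*,\qquad d\tilde z_1=2\,d\tilde z_2-4\,d\log p_*+d\log r_*,
\]
where $\alpha=27/85$. The Jacobian therefore has determinant $\alpha(1+j_2-j_1)=0.339\ldots$ and trace $1+\alpha+j_2-(4-2\alpha)j_1=-0.564\ldots$ Its eigenvalues are complex conjugate, of modulus less than $0.6$.
\end{proof}

For $\omega_0$ we have $f_{\omega_0}(u_*)=-57$. Choose $a>0$ slightly smaller than $u_*$, then $b<b_1$ slightly larger than $v_*$, and put $I=[a,b]$. By Lemma \ref{lem:contr}, there are $c_0>0$ and an open neighbourhood $\mathcal N$ of $\omega_0$ with $\Pi(\overline{\mathcal N})\subset\mathcal N$ such that, for all $\omega\in\overline{\mathcal N}$,
\begin{equation}\label{eq:N}
\begin{gathered}
a<u_*,\qquad v_*<b-5c_0,\qquad f_\omega(a)>-58,\qquad \psi_\omega(a,b_1)<0,\\
D<86,\qquad p_*<27.5,\qquad E>0.65\ \text{ on the contact curve}.
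\end{gathered}
\end{equation}
For small $\eta>0$ consider the open set
\[
\mathcal U=\{f\in C^1(I):\ \|f-f_\omega\|_{C^1(I)}<\eta\ \text{ for some }\omega\in\mathcal N\}.
\]
Let $\psi^L$ be the free wave with profile $f\in\mathcal U$, defined on $a\le u\le v\le b$. By \eqref{eq:grad} it is $O(\eta)$-close to $\psi_\omega$ in $C^1$, and also in $C^2$ away from the axis. Hence, for small $\eta$, the following hold uniformly in $f$.

The derivatives $\psi^L_u$ and $\psi^L_v$ are bounded below. On the contact curve $E>0.64$. The part of that curve where $E\ge0.85$ stays away from the axis, and there $E$ increases outwards with derivative bounded below. There is a single threshold point, $O(\eta)$-close to that of $\psi_\omega$. Formula \eqref{eq:Pi}, evaluated at this point, defines a parameter $\Pi(f)\in\mathcal N$.

\section{Qualitative analysis of the waves on a barrier}\label{sec:barrier}

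The barrier depends on two small parameters, $\tau$ and $d$. We fix $\eta$ first, then $\tau$, then $d$. The constants $c,C>0$ do not depend on these parameters or on $f\in\mathcal U$, while $c_\tau,C_\tau$ may depend on $\tau$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $d\to0$ for fixed $\tau$, uniformly in $f$.

Fix a smooth odd function $\zeta$ with $\zeta(t)=t$ for $|t|\le3/4$, $\zeta'>0$ on $(-1,1)$, and $\zeta=1$ on $[1,\infty)$. Define an even function $Z$, and a function $B$ on $(-\infty,0]$, by
\[
Z(0)=0,\qquad Z'(\sigma)=\zeta(\sigma^3+\tau^3\sigma),\qquad B(-Z(\sigma))=\tfrac12\big(1-Z'(\sigma)^2\big).
\]
Then $B$ is smooth up to $0$ and vanishes on $(-\infty,-1]$. Moreover $B(0)=1/2$ and $B'(-Z)=Z''$, so $B'(0)=\tau^3$. Near $\sigma=0$ we have $B''(-Z)=-6/(\sigma^2+\tau^3)$ and $4Z\le(\sigma^2+\tau^3)^2$. Consequently
\begin{equation}\label{eq:B}
0\le B'\le C\ \text{ and }\ |B''(\chi)|\le C|\chi|^{-1/2}\ \text{ for }\chi<0,\qquad B'\ge\tau^3\ \text{ on }[-c,0].
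\end{equation}

We extend this function smoothly to $\R$ in two ways. The \emph{wall} $B_0$ has $B_0'>0$ on $[0,\infty)$ and bounded second derivative, and does not depend on $d$. For the \emph{barrier}, still called $B$, put $\delta=d^4$. We let $B'$ decrease from $\tau^3$ to $-1/\tau$ on $[0,\delta]$ and stay equal to $-1/\tau$ on $[\delta,\tau/4]$. After that, $B$ decreases to zero and vanishes on $[1,\infty)$, with $\int|B''|\le C_\tau$. The potential is
\begin{equation}\label{eq:U}
U(\psi)=\sum_{n\in\mathbb Z}\Lambda^{2n}B\Big(\frac{\psi-58n}{d}\Big),\qquad \Lambda=\frac{3\cdot27^4}{K_0^3\,r_0\,d\,\tau^4}.
\end{equation}
It is smooth and non-negative, and $U(\psi+58)=\Lambda^2U(\psi)$. Hence \eqref{eq:resc} and \eqref{eq:flat} are unchanged if $\psi$ is lowered by $58$ and lengths are multiplied by $\Lambda$.

We study \eqref{eq:flat} with data $H(a,\cdot)=f\in\mathcal U$. Let $\psi^0$ be the solution with the same data and with potential $B_0(\psi/d)$. Both solutions equal $\psi^L$ where $\psi^L\le-d$.

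\subsection{Reflection}
Let $\Xi_E$ solve $E\,\Xi''=-B_0'(\Xi)$ with $\Xi(s)=s$ for $s\le-1$. Then $E(1-\Xi'^2)=2B_0(\Xi)$, so $\Xi_E$ rises to the height $B_0^{-1}(E/2)$ and descends symmetrically. In particular $\Xi_1$ is a translate of $-Z$.

For $0.6\le E\le1$, the time of ascent from $-1$ is at most
\[
1+\int_{\sigma_0}^1\frac{Z'(\sigma)\,d\sigma}{\sqrt{Z'(\sigma)^2-Z'(\sigma_0)^2}},\qquad Z'(\sigma_0)^2=1-E .
\]
This is bounded independently of $\tau$, because $Z'(\sigma)/\sigma$ increases as long as $Z'\le3/4$. So there are a constant $S\geq 1$, independent of $\tau$, and a small $e_\tau>0$ such that
\[
\Xi_E(S)\le-2,\qquad \Xi_E'(S)=-1\qquad\text{for }\ 0.6\le E\le1+2e_\tau .
\]
Let $v^\sharp$ be the value of $v$ at the point of the contact curve of $\psi^L$ where $E=1+e_\tau$.

\begin{lem}\label{lem:refl}
Let $\eta$, $\tau$ and $d$ be successively small. Then the following hold for $v\le v^\sharp$, with $E=\psi^L_u\psi^L_v$.
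\begin{enumerate}
\item In the strip $-d\le\psi^L\le Sd$, the quantity $|\psi^0/d-\Xi_E(\psi^L/d)|$ is at most $C(\eta+d)$ where $E\le0.9$, and at most $C_\tau d$ where $E\ge0.9$.
\item Where $\psi^L\ge Sd$, the function $\psi^0$ is a free wave and $-28\le\psi^0\le-3d/2$. Moreover $\psi^0\le-c$ at points with $r\le c$ and $v\ge v_*-c$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a point $z$ of the strip, and set $\Xi=\Xi_{E(z)}$ and $e=\psi^0-d\,\Xi(\psi^L/d)$. The part of the past of $z$ where $\psi^L\ge-d$ has diameter at most $Cd$, and $e$ vanishes on the rest of that past. Let $\varpi$ be the oscillation of $E$ on this part. Then $\varpi\le C(\eta+d)$, and $\varpi\le Cd$ if $E(z)\ge0.9$.

Since $\psi^L$ is a free wave, $(re)_{uv}=r\Theta$ with
\[
\Theta=-\frac1d\big[B_0'(\Xi+e/d)-B_0'(\Xi)\big]+\frac1dB_0'(\Xi)\Big(\frac{E}{E(z)}-1\Big).
\]
As $re$ vanishes on the axis, $re(u,v)$ is the integral of $r\Theta$ over $[a,u]\times[u,v]$. It follows that
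\[
|e(u,v)|\le Cd\int_{u-Cd}^u\sup|\Theta(u',\cdot)|\,du',
\]
where the supremum is taken within the past of $z$. Gronwall's inequality gives
\begin{equation}\label{eq:e}
|e|\le C_*\varpi d,\qquad |(re)_v|\le C_*\varpi(r+d).
\end{equation}
Here $C_*$ depends only on bounds for $B_0'$ and $B_0''$ on the range of values visited. In all cases we may take $C_*=C_\tau$. If $E(z)\le0.9$, then $\Xi\le-c$. By \eqref{eq:B} and a continuity argument, we may then take $C_*=C$, provided $\eta$ is small. This proves (1).

In both cases $C_*\varpi$ is small. On the curve $\psi^L=Sd$ we therefore have $-Cd\le\psi^0\le-3d/2$ and
\[
(r\psi^0)_v=d\,\Xi(S)-r\psi_v^L+O\big(C_*\varpi(r+d)\big)\in[-28,\,-3d/2-cr].
\]
Continue $\psi^0$ beyond this curve as a free wave, so that $(r\psi^0)_v$ is constant along ingoing rays. Integrating along outgoing rays, from the curve or from the axis, gives $-28\le\psi^0\le-3d/2$. The wall is thus not met again, and by uniqueness the continuation is the solution. The last claim follows in the same way, since the ingoing rays with $v\ge v_*-2c$ leave the strip at a radius bounded below.
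\end{proof}

By Lemma \ref{lem:refl} there is a first ray $v=v^*<v^\sharp$ on which $\psi^0$ attains the value $0$. It does so at a point $(u^*,v^*)=(u_*,v_*)+o(1)$. For $v\le v^*$ the solution $\psi$ of \eqref{eq:flat} equals $\psi^0$.

\subsection{Passage over the top}
Let $Q(u)$ and $P(v)$ be the values of $\psi^L_u$ and $\psi^L_v$ on the curve $\psi^L=-d$, regarded as functions of $u$ and of $v$ respectively. Near $(u^*,v^*)$ they are $C^1$, with bounded derivatives. Introduce
\[
x=\frac1d\int_{u^*}^uQ,\qquad y=\frac1d\int_{v^*}^vP,\qquad \chi=\frac\psi d,\qquad \chi^0=\frac{\psi^0}d .
\]
The curve $\psi^L=-d$ becomes a line $x+y=-s_0$, with $s_0$ bounded, on which $\chi=-1$ and $\chi_x=\chi_y=1$. The equation becomes
\begin{equation}\label{eq:chi}
\chi_{xy}=-\frac{B'(\chi)}{PQ}-\frac dr\Big(\frac{\chi_x}P-\frac{\chi_y}Q\Big),
\end{equation}
and $\chi^0$ solves the same equation with $B_0$ in place of $B$. On bounded sets $PQ=1+o(1)$.

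\begin{lem}\label{lem:slope}
On bounded sets, $\chi^0=-Z(x+y)+o(1)$ in $C^2$. Moreover $Y=\chi^0_y-\chi^0_x$ satisfies $c_\tau d\le Y\le C_\tau d$ for $|x+y|\le c_\tau$ and $|y|\le1$.
\end{lem}

The proof is given in Appendix \ref{app:slope}. We write $\gamma=c_\tau d$ for the lower bound on $Y$.

For $|x+y|\le1/4$ we have $\chi^0_{xx}\le-\tau^3/2$. On the ray $y\in[0,1]$, the maximum of $\chi^0$ is therefore attained at a single point $x=-y+o(1)$. It vanishes for $y=0$, and its derivative in $y$ is the value of $Y$ at that point. Hence the first zero $x_i(y)$ of $\chi^0$ on this ray satisfies $x_i(0)=0$ and
\begin{equation}\label{eq:entry}
x_i=-y+o(1),\qquad c_\tau\sqrt{dy}\le\chi_x^0(x_i,y)=o(1),\qquad x_i'=-1-Y/\chi^0_x .
\end{equation}
In particular $x_i$ is decreasing and $x_i\le-y$. Thus $\{y\le0\}\cup\{x\le x_i(y)\}$ is a past set on which $\chi^0\le0$, and on it $\chi=\chi^0$.

The next lemma computes the emitted wave. In it, $X=S+2$ and the constants may depend on $M$.

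\begin{lem}\label{lem:pass}
Fix $M\ge1$, and let $\tau$ and then $d$ be small. For $0\le y\le M\tau^4$,
\[
\chi_y(X,y)=-1+(3y/\tau^4)^{1/3}+O(\tau^{1/3}).
\]
If also $y\ge\tau^4/M$, then
\[
\chi_{yy}(X,y)=(1+O(\tau))\,\frac{d}{dy}(3y/\tau^4)^{1/3}.
\]
\end{lem}

\begin{proof}
Put $F=-B'$. Since $|F|\le C_\tau$, the solution of \eqref{eq:chi} exists for $x\le X$ and $0\le y\le M\tau^4$, with gradient bounded by $C_\tau$. Hence
\begin{equation}\label{eq:chi2}
\chi_{xy}=(1+o(1))F(\chi)+o(1).
\end{equation}
Let $A^3=3(M+1)$. We argue by continuity in $y$, under the hypothesis
\begin{equation}\label{eq:boot}
\chi_y\ge\gamma/2,\quad x\le A\tau,\quad \chi\le\tau/4\qquad\text{at all points where }\chi\ge0 .
\end{equation}
These inequalities hold strictly for $y=0$, and we shall recover each of them in strict form.

\emph{Step 1: the set $\chi\ge0$.} On each ingoing ray, $|F|\le1/\tau$ on a set of length at most $C\tau$, and $|F|\le C$ elsewhere. Hence $|\chi_y|\le C$ and
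\begin{equation}\label{eq:small}
|\chi(x,y)-\chi(x,0)|\le C\tau^4 .
\end{equation}
This improves the last inequality in \eqref{eq:boot}. It also gives $\chi\ge-C\tau^4$ for $0\le x\le A\tau$. By \eqref{eq:B} and \eqref{eq:chi2}, we then have $-C\tau^2\le\chi_{xy}<0$ at the points of this range where $\chi\le0$.

By \eqref{eq:boot}, an outgoing ray $x=\mathrm{const}$ which reaches $\chi=0$ remains in $\chi>0$ afterwards. By Lemma \ref{lem:slope} and $\chi_x(0,0)=0$,
\[
\chi_x(x,0)=-(1+o(1))Z'(x)\qquad\text{for }x>0 .
\]
Integrating $\chi_{xy}$ in $y$, we find $\chi_x<0$ wherever $x>0$ and $\chi\le0$. For $x\le A\tau$ this follows from the sign of $\chi_{xy}$, and for $x\ge A\tau$ from $\chi_{xy}\le o(1)$.

It follows that, on each ingoing ray, $\{\chi\ge0\}$ is an interval $[x_i(y),x_e(y)]$. Here $x_e(0)=0$. For $y>0$ we have $x_e>0$ and $x_e'=\chi_y/|\chi_x|$, where
\begin{equation}\label{eq:Qe}
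|\chi_x(x_e,y)|=(1+o(1))(x_e^3+\tau^3x_e)+\theta,\qquad 0\le\theta\le C\tau^2y .
\end{equation}

\emph{Step 2: the layer $0\le\chi\le\delta$.} An outgoing ray crosses this layer within a $y$-interval of length $2\delta/\gamma\le C_\tau d^3$. We have $x_ex_e'\le C_\tau$ by \eqref{eq:Qe}, and $|x_i'|\le1+C_\tau\sqrt{d/y}$ by \eqref{eq:entry}. So the layer meets each ingoing ray in a set of measure at most $C_\tau d^{3/2}$.

Outside the layer, $F=1/\tau$ on $[x_i,x_e]$. Integrating \eqref{eq:chi2} along this interval gives
\[
\chi_y(x,y)=\chi_y(x_i,y)+(1+o(1))\frac{x-x_i}\tau+O(C_\tau d^{3/2}),
\]
where $\gamma\le\chi_y(x_i,y)=o(1)$. Since $C_\tau d^{3/2}=o(1)\gamma$, this improves the first inequality in \eqref{eq:boot}. It also yields
\begin{equation}\label{eq:Pe}
(1-o(1))\frac{x_e+y}\tau\le\chi_y(x_e,y)\le\frac{x_e+y}\tau+o(1).
\end{equation}

\emph{Step 3: the exit curve.} Equations \eqref{eq:Qe} and \eqref{eq:Pe} give first $dy/dx_e\le C\tau^3$, and hence $y\le C\tau^3x_e$. Inserting this bound in the same two equations, we obtain
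\begin{equation}\label{eq:exit}
\frac{dy}{dx_e}=\tau x_e^2+O(\tau^4),\qquad y=\frac{\tau x_e^3}3+O(\tau^5).
\end{equation}
Thus $x_e<A\tau$, and the continuity argument is complete.

\emph{Step 4: the emitted wave.} By \eqref{eq:B}, $F$ is H\"older continuous of exponent $1/2$ on $(-\infty,0]$, uniformly in $\tau$. Together with \eqref{eq:small}, this gives $F(\chi)=-Z''(x)+O(\tau^2)$ for $x_e\le x\le X$. Therefore
\[
\chi_y(X,y)=\chi_y(x_e,y)-Z'(X)+Z'(x_e)+O(\tau^2)=\frac{x_e}\tau-1+O(\tau^2).
\]
The first claim now follows from \eqref{eq:exit}.

\emph{Step 5: its derivative.} Let $y\ge\tau^4/M$, so that $x_e=(1+O(\tau))(3y/\tau)^{1/3}$. Differentiating \eqref{eq:chi} gives
\[
\partial_x\chi_{yy}=(1+o(1))F'(\chi)\chi_y+o(1)(1+|\chi_{yy}|),
\]
and $\chi_{yy}=O(1)$ at $x=x_i$. We integrate from $x_i$ to $X$, writing $dx=d\chi/\chi_x$. The function $F'$ is non-negative on $[0,\delta]$, with integral $1/\tau+\tau^3$, and it vanishes on $[\delta,\tau/4]$.

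By Step 2, within each of the two crossings of the layer, $\chi_x$ and $\chi_y$ differ by $O(C_\tau d^{3/2})$ from their values at the corresponding endpoint $x_i$ or $x_e$. At $x_i$ we have $\chi_x\ge c_\tau\sqrt d$ and $\chi_y-\chi_x\le C_\tau d$. So $\chi_y/\chi_x=1+o(1)$ in the first crossing, which contributes $O(1/\tau)$. By \eqref{eq:Qe} and \eqref{eq:Pe}, the second crossing contributes
\[
\frac{1+O(\tau)}{\tau^2x_e^2}=(1+O(\tau))\frac d{dy}(3y/\tau^4)^{1/3},
\]
which is of order $\tau^{-4}$. For $x>x_e$ we have $|\chi_x|\ge c\tau^3$. By \eqref{eq:B}, this part contributes at most $C\tau^{-3}\int_{-1}^0|\chi|^{-1/2}d\chi=O(\tau^{-3})$.
\end{proof}

\subsection{The next wave}
We now follow the emitted wave to the centre, in the variables
\[
\tilde u=\Lambda(u-v^*),\qquad \tilde v=\Lambda(v-v^*),\qquad \tilde\psi=\psi-58,\qquad \tilde H=H-58 .
\]

\begin{prop}\label{prop:flat}
Let $\eta$, $\tau$ and $d$ be successively small. For every $f\in\mathcal U$, the solution of \eqref{eq:flat} exists in the region
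\[
\mathcal T=\{a\le u\le v,\ \tilde u\le a,\ \tilde v\le b_1\}
\]
and satisfies $|\psi|\le58$ there. Moreover $v^*\le b-4c_0$, and on the cone $\tilde u=a$, in the variable $\tilde v$,
\[
\|\tilde H-f_{\Pi(f)}\|_{C^1(I)}<\eta/2 .
\]
\end{prop}

\begin{proof}
The bound on $v^*$ follows from \eqref{eq:N}. Write $\tilde\omega=\Pi(f)=(\tilde D,\tilde K)$, and let $R$ be a large constant, independent of $\tau$ and $d$.

We have $y=(1+o(1))\,p_*(v-v^*)/(r_*d)$. By the choice of $\Lambda$ in \eqref{eq:U}, this means
\[
3y/\tau^4=(1+o(1))(\tilde K/p_*)^3\,\tilde v .
\]
On the cone $x=X$ we have $H=\psi+r\psi_v=p_*\chi_y+o(1)$. Likewise, $\partial_{\tilde v}H$ equals $p_*\chi_{yy}\,dy/d\tilde v$ up to $o(1)$. We apply Lemma \ref{lem:slope} for $\tilde v\le0$ and Lemma \ref{lem:pass} for $\tilde v\ge0$, and obtain on this cone
\begin{equation}\label{eq:out}
\tilde H=f_{\tilde\omega}(\tilde v)+O(\tau^{1/3})\qquad\text{in }C^0[-R,b_1]\text{ and in }C^1[a,b_1].
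\end{equation}

We claim that the wave is free between the cones $x=X$ and $\tilde u=-R$. For $v\le v^*$ this is Lemma \ref{lem:refl}(2), since the cone $x=X$ lies beyond the strip. For $0\le\tilde v\le b_1$, the free continuation has $|H|\le C$, so that
\[
|\psi(u,v)-\psi^0(u,v^*)|\le C/(\Lambda r).
\]
Where $r\ge c$, the right-hand side is at most $C\tau^4d<d/2$. Where $R/\Lambda\le r\le c$, it is at most $C/R$. For large $R$, Lemma \ref{lem:refl}(2) gives $-29<\psi<-d$ in both cases. No barrier is met, and the claim follows. Thus \eqref{eq:out} holds on the cone $\tilde u=-R$ as well.

It remains to treat the region $-R\le\tilde u\le a$, $\tilde v\le b_1$. We use the new variables, with $\tilde r=\Lambda r$, in which the equation is again \eqref{eq:flat}. In this region $-86<\psi_{\tilde\omega}\le\psi_{\tilde\omega}(a,b_1)\le-c$ by \eqref{eq:N}. As long as $\tilde\psi$ is close to $\psi_{\tilde\omega}$, it meets only the barrier $n=-1$ of \eqref{eq:U}. On this barrier
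\[
\sup|U'|+\int|U''|\le C_\tau\Lambda^{-2}d^{-1}=o(1).
\]
Integrating \eqref{eq:flat} along characteristics, we conclude by continuity that
\[
\tilde H-f_{\tilde\omega}(\tilde v),\qquad (\tilde r\tilde\psi)_{\tilde u}+f_{\tilde\omega}(\tilde u),\qquad \tilde\psi-\psi_{\tilde\omega}
\]
are all $O(\tau^{1/3})$ throughout the region. In particular $|\psi|\le58$ in the whole of $\mathcal T$.

Finally, take a ray with $\tilde v\in I$, so that $f_{\tilde\omega}(\tilde v)\ge-58+c$. At a point of this ray where $|\tilde\psi+58|\le d$, the average of the non-decreasing function $f_{\tilde\omega}$ over $[\tilde u,\tilde v]$ is $-58+O(\tau^{1/3})$. This forces $f_{\tilde\omega}(\tilde u)\le-58-c$. Hence
\[
\tilde r\,\tilde\psi_{\tilde u}=\tilde\psi+(\tilde r\tilde\psi)_{\tilde u}\ge c ,
\]
and the ray crosses the barrier once, transversally. Along the ray,
\[
\partial_{\tilde u}\partial_{\tilde v}\tilde H=-U'(\tilde\psi)-U''(\tilde\psi)(\tilde H-\tilde\psi),
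\]
so $\partial_{\tilde v}\tilde H$ changes by at most $C(\sup|U'|+\int|U''|)=o(1)$. The total error in $C^1(I)$ is $O(\tau^{1/3})$, which is less than $\eta/2$ for small $\tau$.
\end{proof}

\section{Gravitational collapse models}\label{sec:grav}

From now on $\eta$, $\tau$ and $d$ are fixed as in Proposition \ref{prop:flat}, with $d$ so small that $\Lambda$ is large compared with $1/\eta$ and $|I|/c_0$. Constants may now depend on $U$, but not on $\varepsilon$. One step of the cascade takes place in a compact region with a fixed smooth potential, so it survives the coupling to gravity.

\begin{lem}\label{lem:grav}
Let $\varepsilon,\beta>0$ be small enough. Let $\hat U\ge0$ be smooth, with $\|\hat U-U\|_{C^2[-60,60]}\le\beta$, and let $f\in\mathcal U$. Consider \eqref{eq:resc} with potential $\hat U$ and data $H(0,r)=f(a+r)$, $0\le r\le|I|$.

Then there is a time $T$, with $c\le T\le|I|-3c_0$, such that the solution exists in the past of the segment $\{u=T,\ r\le|I|/\Lambda\}$. In this region $2m/r+\log g\le C\varepsilon^2$. Moreover, the function
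\[
v\mapsto H\big(T,(v-a)/\Lambda\big)-58,\qquad v\in I,
\]
belongs to $\mathcal U$.
\end{lem}

The proof is given in Appendix \ref{app:grav}. We can now state the main result.

\begin{teo}\label{thm:main}
For every $\mu_0\in(0,1)$ there are constants $\kappa,\beta_0>0$ and a smooth periodic function $W\ge0$, vanishing near $0$, with the following property. Suppose that $V\in\mathfrak P$ satisfies
\begin{equation}\label{eq:class}
\limsup_{\phi\to+\infty}\ \sum_{j=0}^2\Big|\frac{d^j}{d\phi^j}\big(e^{-\kappa\phi}V(\phi)-W(\phi)\big)\Big|<\beta_0 .
\end{equation}
Then there is an open set $\mathcal O\subset\mathcal X$, containing smooth compactly supported functions, such that every datum in $\mathcal O$ forms a naked singularity. In the whole development, $2m/r\le\mu_0$.
\end{teo}

\begin{proof}
Fix small $\varepsilon$ and $\beta$, and put
\[
V_*(\phi)=\varepsilon^2U(\phi/\varepsilon-29),\qquad \kappa=\frac{\log\Lambda}{29\,\varepsilon},\qquad W=e^{-\kappa\phi}V_* .
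\]
Then $W$ has period $58\varepsilon$ and vanishes near $0$.

At stage $n$ we measure lengths in units of $\ell_n=\Lambda^{-n}$ and write $\phi=\varepsilon(\psi+29+58n)$. This turns \eqref{eq:efe} into \eqref{eq:resc}, with potential
\[
U_n(\psi)=\varepsilon^{-2}\ell_n^2\,V\big(\varepsilon(\psi+29+58n)\big).
\]
We choose $\beta_0\le\varepsilon^2$ so small that \eqref{eq:class} implies $\|U_n-U\|_{C^2[-60,60]}\le\beta$ for all large $n$. We take $N>0$ so large that this holds for $n\ge N$.

\emph{The data.} Let $\mathcal O$ be the set of $\phi_0\in\mathcal X$ such that, with $h_0=(r\phi_0)'$,
\begin{gather}
v\mapsto\varepsilon^{-1}h_0\big(\ell_N(v-a)\big)-29-58N\quad\text{belongs to }\mathcal U,\label{eq:O1}\\
\sup_{r>0}\ \frac1r\int_0^r\Big(\tfrac12\phi_0'(s)^2+V(\phi_0(s))\Big)s^2\,ds<C_0\varepsilon^2 .\label{eq:O2}
\end{gather}
Since $V(0)=V'(0)=0$, the left-hand side of \eqref{eq:O2} is continuous on $\mathcal X$, and the total mass is finite. In particular $\mathcal O$ is open.

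To exhibit an element of $\mathcal O$, define $\phi_0$ on $r\le|I|\ell_N$ by taking $f_{\omega_0}$ in \eqref{eq:O1}. Continue it smoothly for larger $r$, so that
\[
|r\phi_0'|\le C\varepsilon,\qquad 0\le\phi_0\le\max\Big\{0,\ 58\varepsilon N+C\varepsilon-\frac4\kappa\log\frac r{\ell_N}\Big\}.
\]
This function is supported in $r\le C\ell_N^{1/2}$, and $r^2e^{\kappa\phi_0}\le C$ on its support. By \eqref{eq:class} we have $V\le C\varepsilon^2e^{\kappa\phi}+C_V$ for $\phi\ge0$, where only $C_V$ depends on $V$. Hence $r^2V(\phi_0)\le C\varepsilon^2+CC_V\ell_N$. For large $N$, condition \eqref{eq:O2} therefore holds with a constant $C_0$ that depends only on $U$.

\emph{The singularity.} Let $\phi_0\in\mathcal O$. Iterating Lemma \ref{lem:grav}, we obtain times $0=u_N<u_{N+1}<\cdots$ with
\[
u_{n+1}-u_n\le(|I|-3c_0)\ell_n ,
\]
such that the rescaled profile on the segment $\{u=u_n,\ r\le|I|\ell_n\}$ belongs to $\mathcal U$. These times converge to some $u_\infty<\infty$.

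On the axis, the scalar curvature equals $-h_r^2/2+8V$. At $u=u_n$ we have $h_r\ge c\varepsilon/\ell_n$. We also have $V\le\beta\varepsilon^2/\ell_n^2$ there, because $U(f(a))=0$ for $f\in\mathcal U$. For small $\beta$, the curvature at these points is thus at most $-c\varepsilon^2\ell_n^{-2}$, which tends to $-\infty$.

\emph{The exterior.} Put $u_n=0$ for integers $n<N$. For each $n\in\mathbb Z$, let $\Gamma_n$ be the ingoing ray through $(u_n,|I|\ell_n)$, and let $r_n(u)$ be its radius. By \eqref{eq:mass}, as long as $2m/r<1$, the mass is non-negative, non-decreasing in $r$ and non-increasing along ingoing rays. Using the data on $u=u_n$, we get
\begin{equation}\label{eq:mn}
m\le C_1\varepsilon^2\ell_n\qquad\text{on and inside }\Gamma_n,\ \text{ for }u\ge u_n .
\end{equation}

Let $j\ge N$ and $u_j\le u\le u_{j+1}$. Inside $\Gamma_{j+1}$ the solution is controlled by Lemma \ref{lem:grav}, and $r_{j+1}(u)\ge|I|\ell_{j+1}$. We claim that
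\begin{equation}\label{eq:rn}
r_n(u)\ge c_0\ell_n\qquad\text{for all }n\le j .
\end{equation}
We prove this by continuity in $u$, working inside an arbitrary fixed outer ray. The constants will not depend on that ray.

Assume \eqref{eq:rn}. By \eqref{eq:mn}, between $\Gamma_{n+1}$ and $\Gamma_n$ we have
\[
2m/r\le2C_1\Lambda\varepsilon^2/c_0<\min(\mu_0,1/2),
\]
provided $\varepsilon$ is small. Then $r\phi_r^2\le4m_r/r$ by \eqref{eq:mass}, so $\log g$ increases by at most $C_2\varepsilon^2$ across each of these shells. On $\Gamma_n$ this gives
\begin{equation}\label{eq:gn}
\bar g\le g\le\exp\big(C_2\varepsilon^2(j-n+2)\big).
\end{equation}
After the time $u_n$, the ray $\Gamma_n$ therefore moves inwards by at most
\[
(|I|-3c_0)\,\ell_n\sum_{k\ge0}\Lambda^{-k}e^{C_2\varepsilon^2(k+2)}\le(|I|-2c_0)\,\ell_n ,
\]
since $\Lambda$ is large and $\varepsilon$ is small. This improves \eqref{eq:rn}.

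The solution cannot break down while these bounds hold. Indeed, between $\Gamma_{j+1}$ and the outer ray, $r$ is bounded above and below, and $\int r\phi_r^2\,dr$ is bounded. So $\phi$ and $\bar g_r$ are bounded. The last equation in \eqref{eq:efe} is then linear in $h$ along rays, with bounded coefficients, and $h$ is bounded. The same argument, applied to the differentiated equation, bounds $h_r$. As $r_n\to\infty$ for $n\to-\infty$, the solution exists on the whole strip $u<u_\infty$, with $2m/r\le\mu_0$.

\emph{Null infinity.} The total mass is finite, so outside $\Gamma_0$ the function $\log g$ increases by a bounded amount. By \eqref{eq:gn}, for $u_j\le u\le u_{j+1}$ we have $g(u,\infty)\le C'e^{C_2\varepsilon^2j}$, with $C'$ independent of $j$. Since $e^{C_2\varepsilon^2}<\Lambda$,
\[
\int_0^{u_\infty}g(u,\infty)\,du<\infty .
\]
By the Raychaudhuri equation, $r$ is a concave function of the affine parameter along a radial null geodesic. If $dr/ds=-1$ initially, the affine length is therefore at most the total decrease of $r$. This decrease is $\int\bar g\,du$, which is bounded by the integral above.
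\end{proof}

\subsection{Examples}

\begin{ex}\label{ex:trig}
Let $L$ be the period of $W$. The function $W/(1-\cos(2\pi\phi/L))$ is smooth and non-negative, so it can be approximated in $C^2$ by a positive trigonometric polynomial $W_1$. Theorem \ref{thm:main} thus applies to an entire function of the form
\[
V(\phi)=e^{\kappa\phi}\big(1-\cos(2\pi\phi/L)\big)W_1(\phi).
\]
\end{ex}

\begin{ex}\label{ex:local}
Condition \eqref{eq:class} concerns only large values of $\phi$. Any $V_0\in\mathfrak P$ can therefore be modified on a half-line $[\phi_1,\infty)$, with $\phi_1$ arbitrarily large, so that the theorem applies. If $V_0$ is a polynomial, such as a mass term or a quartic potential, one may also take $V=V_0+e^{\kappa\phi}W$.
\end{ex}

\begin{ex}
The potential $\phi^2+e^{\kappa\phi}W$ has a single zero and diverges as $|\phi|\to\infty$. A small perturbation, supported away from the origin, makes all its critical points non-degenerate and preserves \eqref{eq:class}. The resulting potential belongs to the classes $\mathfrak V$ and $\mathfrak E$ of \cite{ggm}.
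\end{ex}

\section{Discussion and Conclusions}

We have shown that the naked singularities of a self-interacting scalar field need not be exceptional, even when the data are smooth, the potential is analytic and the dominant energy condition holds. In contrast with \cite{z}, nothing singular is built into the data. In contrast with \cite{hhm}, the potential is never negative. The singularity starts at the centre, as the theorem of Dafermos \cite{daf} requires, and our continuation argument in the exterior follows his. By Example \ref{ex:local}, no knowledge of $V$ on a bounded range of field values is enough to establish censorship. Moreover, $2m/r$ can be kept as small as we wish, so the regularity criterion of \cite{c93}, based on the smallness of the mass ratio, has no counterpart for general $V\ge0$.

The idea of designing a positive potential so as to produce a singularity with a discrete scaling is due to Tao \cite{tao}, who used it for a system of forty wave equations in flat space. Blow-up for real defocusing power nonlinearities was recently obtained in higher dimensions \cite{cip,swz}. These constructions do not involve gravity, and their methods differ from ours. The expanding region of Lemma \ref{lem:pass} is a relative of the accelerating bubbles of Coleman \cite{col}. Here the shape of the top of the barrier determines the profile of the emitted wave, and the exponent $1/3$ of that profile makes the cascade stable.

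The theorem has three limitations. The perturbations are spherically symmetric, and the focusing we use may well be destroyed by non-spherical ones. They are also regular, so instability under the rough perturbations of \cite{c99} is not excluded. Finally, our potentials oscillate at infinity, and their descending slopes are essential to the proof. They do not belong to the class $\mathfrak C$ of eventually monotone potentials, for which homogeneous collapse is analyzed in \cite{ggm}. For that class, the question of genericity in inhomogeneous collapse is not settled here.

\appendix

\section{Monotonicity of the reflected wave}\label{app:slope}

\begin{proof}[Proof of Lemma \ref{lem:slope}]
The function $\chi^0$ solves \eqref{eq:chi}, with $B_0$ in place of $B$, and has the data $\chi^0=-1$, $\chi^0_x=\chi^0_y=1$ on $x+y=-s_0$. By Gronwall's inequality,
\[
\chi^0=\Xi_1(x+y+s_0-1)+o(1)\qquad\text{in }C^1
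\]
on bounded sets. Now $\Xi_1$ is a translate of $-Z$, the function $Z$ vanishes only at $0$, and $\chi^0(0,0)=0$. So the limit is $\Xi(s):=-Z(s)$, with $s=x+y$.

On the initial line $\chi^0_{xx}=\chi^0_{yy}=\chi^0_{xy}=O(d)$. Differentiating \eqref{eq:chi} and integrating along characteristics gives the convergence in $C^2$.

Write $(\partial_y-\partial_x)(PQ)=d\cdot k$, where $k=P'Q/P-PQ'/Q$. On the curve $\psi^L=-d$, the function $k$ is the outward derivative of $E$. The functions $P',Q'$ are within $C\eta+o(1)$ of the corresponding continuous functions for a model wave. By Section \ref{sec:free}, there is thus a constant $k_0>0$ with $k_0\le k\le C$ on bounded sets.

Applying $\partial_y-\partial_x$ to \eqref{eq:chi}, we find
\[
Y_{xy}=-\frac{B_0''(\chi^0)}{PQ}\,Y+d\,\frac{B_0'(\chi^0)\,k}{(PQ)^2}+O(d)\big(|Y_x|+|Y_y|\big)+O(C_\tau d^2).
\]
The Cauchy data of $Y$ on the initial line vanish. Hence $|Y|+|\nabla Y|\le C_\tau d$. Moreover $Y/d=\hat Y+o(1)$, where $\hat Y$ has zero data and solves
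\[
\hat Y_{xy}=-B_0''(\Xi)\,\hat Y+B_0'(\Xi)\,k .
\]

Let $Y_0(s)$ solve $Y_0''+B_0''(\Xi)Y_0=B_0'(\Xi)$, with zero data at $s=-s_0$. For $s<0$ we have $\Xi'>0$, and we may write $\hat Y-k_0Y_0=\Xi'w$. Using $\Xi''=-B_0'(\Xi)=-Z''$, we obtain
\[
\Xi'\,w_{xy}=Z''(s)\,\big(w_x+w_y+k-k_0\big).
\]
All the coefficients and the source are non-negative, and the data vanish. Picard iteration gives $w_x,w_y\ge0$, and so $\hat Y\ge k_0Y_0$ for $s\le0$.

Finally, $(\Xi'Y_0'-\Xi''Y_0)'=(B_0(\Xi))'$. Integrating up to $s=0$ gives $\tau^3Y_0(0)=1/2$. Thus $\hat Y\ge k_0/(2\tau^3)$ on the line $s=0$. Since $|\nabla\hat Y|\le C_\tau$, the required lower bound holds for $|s|\le c_\tau$.
\end{proof}

\section{Coupling one step to gravity}\label{app:grav}

\begin{proof}[Proof of Lemma \ref{lem:grav}]
Let $\psi^\flat,H^\flat$ be the solution of Proposition \ref{prop:flat}, written in the coordinates $(u,r)$ with the initial cone moved to $u=0$. Put $T=v^*-a+a/\Lambda$, so that $c\le T\le|I|-3c_0$. We have $|\psi^\flat|\le58$ and
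\begin{align*}
(\partial_u-\partial_r)H^\flat&=-rU'(\psi^\flat),\\
(\partial_u-\partial_r)H_r^\flat&=-U'(\psi^\flat)-U''(\psi^\flat)(H^\flat-\psi^\flat).
\end{align*}
Hence $|H^\flat|+|H^\flat_r|\le A_0$ in $\mathcal T$, uniformly in $f\in\mathcal U$. Let $A_1$ be a bound for $|f'|$ on $\mathcal U$; it does not depend on $\tau$ or $d$.

We solve \eqref{eq:resc} inside the ingoing ray whose flat counterpart is $\tilde v=(b+b_1)/2$. We argue by continuity, under the hypotheses
\[
|H-H^\flat|\le1,\qquad |H_r|\le A_0+2A_1+1 .
\]
Since $\psi$ is the average of $H$ over $[0,r]$, we have $|\psi|\le59$, and $\psi_r$ and $r\psi_{rr}$ are bounded. The first two equations of \eqref{eq:resc} then show that $g-1$, $\bar g-1$, $g_r$, $\bar g_r$ and $\bar g_{rr}$ are $O(\varepsilon^2)$.

In particular $2m/r+\log g\le C\varepsilon^2$, and ingoing rays deviate from flat ones by $O(\varepsilon^2)$. So, for small $\varepsilon$, our domain lies in $\mathcal T$ and reaches beyond the segment $\{u=T,\ r\le|I|/\Lambda\}$. Moreover
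\begin{align*}
\D H&=-rU'(\psi)+O(\varepsilon^2+\beta),\\
\D H_r&=-U'(\psi)-U''(\psi)(H-\psi)+O(\varepsilon^2+\beta).
\end{align*}

On each cone $|\psi-\psi^\flat|\le\sup|H-H^\flat|$, and $\D H^\flat=-rU'(\psi^\flat)+O(\varepsilon^2)$. Gronwall's inequality therefore gives
\[
H-H^\flat=O(\varepsilon^2+\beta).
\]
Next, integrate the equations for $H_r$ and $H_r^\flat$ along the curved ray and the flat ray that end at the same point. The initial values differ by at most $2A_1$, and the sources by $O(\varepsilon^2+\beta)$. Hence
\[
|H_r-H^\flat_r|\le2A_1+O(\varepsilon^2+\beta).
\]
These two estimates close the continuity argument.

The final rescaling divides derivatives by $\Lambda$. The rescaled profile on $u=T$ thus differs from the flat one, in $C^1(I)$, by at most $2A_1/\Lambda+O(\varepsilon^2+\beta)<\eta/2$. By Proposition \ref{prop:flat}, it is within distance $\eta$ of $f_{\Pi(f)}$. Since $\Pi(f)\in\mathcal N$, it belongs to $\mathcal U$.
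\end{proof}

\end{document}
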